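\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\def\g{\mathfrak g}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\KK{\mathbb K}
\def\cU{\mathcal U}
\def\cI{\mathcal I}
\def\cX{\mathcal X}
\def\cO{\mathcal O}
\def\al{\alpha}
\def\lm{\lambda}
\def\Lm{\Lambda}
\def\vep{\varepsilon}
\def\vp{\varphi}
\def\ot{\otimes}
\def\lan{\langle}
\def\ran{\rangle}
\def\bi{\mathbf i}
\def\bj{\mathbf j}
\def\binf{B_\infty}
\def\eit{\tilde e_i}
\def\fit{\tilde f_i}

\title{Geometric crystals and path realizations\\ for all affine types and all Dynkin nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

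\begin{abstract}
\noindent
A positive geometric crystal is constructed for every affine Lie algebra and
every Dynkin node $k\ne0$, as conjectured by Kashiwara, Nakashima and Okado.
Its ultra-discretization is the limit of a coherent family of (combinatorial)
perfect crystals. Path realizations of the level 0 part of the modified quantum
affine algebra and subtraction-free Yang--Baxter maps are obtained in all types.
\end{abstract}

\section{Introduction}

The crystal of a modified quantum algebra is the direct sum of the crystals
$B(\infty)\ot T_\lm\ot B(-\infty)$ \cite{K2}. For $\widehat{\mathfrak{sl}}_2$,
Nakashima \cite{N1} made the level 0 part explicit by writing its elements as
doubly infinite sequences of integers. His tool was a crystal $\binf$ with
underlying set $\ZZ$, together with an isomorphism
\begin{equation}\label{main}
B(\infty)\cong B(\infty)\ot\binf .
\end{equation}
This isomorphism is due to Kang, Kashiwara and Misra \cite{KKM}, who obtained
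$\binf$ as a limit of perfect crystals. The abstract structure of the level 0
part is now known in all affine types \cite{K3,BN}. The crystals $\binf$,
however, have been constructed only in special cases.

Kashiwara, Nakashima and Okado \cite{KNO1} proposed a general source for them.
Let $\g$ be an affine Lie algebra and $k\neq0$ a Dynkin node. For $\mu$ in the
orbit of the $k$-th fundamental coweight, write the translation $t_\mu$ as
$\tau s_{i_1}\cdots s_{i_n}$ with a diagram automorphism $\tau$. Let the torus
$\{Y_{i_1}(c_1)\cdots Y_{i_n}(c_n)\}$ (see 2.1) act on the corresponding extremal
line of the $k$-th fundamental module. They conjectured that these tori are
charts of one positive geometric crystal, whose ultra-discretization is the limit
of a coherent family of perfect crystals for the Langlands dual $\g^L$.

The cases known to us are $k=1$ in non-exceptional types \cite{KNO1}, one node in
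each of $G_2^{(1)}$ and $D_4^{(3)}$ \cite{N3,IMN}, type $A_n^{(1)}$
\cite{MN,F1}, and spin nodes in small rank (see \cite{MP}). For recent work on
cominuscule nodes see \cite{D}. Birational $R$ maps were constructed for $k=1$
in several classical types \cite{KNO2} and for all nodes in type $A_n^{(1)}$
\cite{F2}. We prove the following.

\begin{thm}\label{intro}
Let $\g$ be any affine Lie algebra and $k\ne0$ any node.
\begin{enumerate}
\item The tori above are charts of a positive $\g$-geometric crystal $X_k$, which
maps to the projective space of the fundamental module
(Theorem \ref{geom}, Proposition \ref{fund}).
\item Its ultra-discretization $\binf$ satisfies \eqref{main} for $\g^L$, and
$u_\infty\ot\binf$ is the union of the Demazure crystals
$B_{t_\mu\tau^{-1}}(\infty)$ (Theorem \ref{iso}).
\item $\binf$ is the limit of a coherent family of perfect crystals
(Theorem \ref{perf}).
\item The level 0 part of the crystal of the modified quantum algebra of $\g^L$
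is realized by doubly infinite paths in $\binf$ (Theorem \ref{path}).
\item For any two nodes there is a subtraction-free birational $R$ map, and these
maps satisfy the Yang--Baxter equation (Theorem \ref{R}).
\end{enumerate}
\end{thm}

Here ``perfect'' refers to the combinatorial axioms in Definition \ref{dfperf}.
The definition in \cite{KMN} also requires the crystal to come from a module over
the quantum affine algebra. We neither prove nor use that property.

The variety $X_k$ is an orbit in an affine Grassmannian. Its generic point is
represented by a unique rational loop which is triangular at $0$ and at $\infty$
and has one prescribed singularity. Thus it is a unipotent crystal in the sense
of Berenstein and Kazhdan \cite{BK1}. In type $A$ the simplest such loops are the
whirls and curls of Lam and Pylyavskyy \cite{LP1,LP2}. The difficult point is that
the changes of charts are subtraction-free. We reduce it to the positivity of a
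Darboux transformation. We then factor a positive loop into a rank one part and a
part on which this transformation is trivial. The factorization is modelled on
that of zastava spaces (see \cite{FKR}), and its proof uses the twist and the
Chamber Ansatz of \cite{BFZ,BZ}.

Sec.2 fixes notations. The factorization is proved in Sec.3 and applied to the
Darboux transformation in Sec.4. In Sec.5 we construct $X_k$, and in Sec.6 we
determine its ultra-discretization. Paths and $R$ maps are treated in Sec.7.

\section{Notations and Preliminaries}

\subsection{Loop groups}

Let $\g$ be of type $X_N^{(r)}$, with simple roots $\al_i$ $(i\in I)$, null root
$\delta=\sum a_i\al_i$ and Weyl group $W$. The node $0$ is the usual one; in type
$A_{2n}^{(2)}$ we take the one with the longest simple root. Thus $a_0=1$. Put
$W_0=\lan s_i\mid i\ne0\ran$.

Let $G$ be the adjoint group of type $X_N$, with maximal torus $H$ and pinned
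automorphism $\sigma$ of order $r$. Put $T=H^\sigma$, $A=\CC[z^{\pm1}]$ and
$K=\CC(z)$. For a $\sigma$-stable subgroup $F\subset G$ and
$R=A,K,\CC((z^{\pm1}))$, set
$$F_R=\{g\in F(R)\mid g(e^{2\pi\sqrt{-1}/r}z)=\sigma g(z)\}.$$
The Lie algebra of $G_A$ is $[\g,\g]$ modulo its center. The generator $e_0$ has
degree one in $z$ and the other $e_i$ have degree zero. Let
$\cI^\pm=T\cU^\pm\subset G_{\CC((z^{\pm1}))}$ be the opposite Iwahori subgroups.
The expansions of $g\in G_K$ at $0$ and $\infty$ are written $g|_0$ and
$g|_\infty$.

Put $x_i(a)=\exp(ae_i)$, $y_i(a)=\exp(af_i)$ and
$\bar s_i=x_i(-1)y_i(1)x_i(-1)$, and define $\bar w$ by a reduced word of $w$. Set
\begin{equation}\label{Y}
Y_i(c)=y_i(1/c)\al_i^\vee(c)=x_i(c)\,\bar s_i\,x_i(1/c).
\end{equation}
For a word $\bi=(i_1,\dots,i_n)$ write
$y_\bi(a)=y_{i_1}(a_1)\cdots y_{i_n}(a_n)$, and similarly $Y_\bi(c)$. Let
$\chi_i^\pm:\cU^\pm\to\CC$ be the characters dual to $e_i$ and $f_i$.

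The torus $\widetilde T=T\times\CC^\times$, whose second factor rescales $z$, acts
on $G_K$ and has coordinates $\al_i$ $(i\in I)$. Composing inversion with the
element all of whose coordinates are $-1$, we get an anti-automorphism $\iota$. It
fixes $x_i(a)$, $y_i(a)$ and $\bar s_i$, and it sends $Y_i(c)$ to $Y_i(1/c)$.

A node $k\ne0$ is a $\sigma$-orbit of nodes of $G$, and we choose one member of
it. Applying $1+\sigma+\dots+\sigma^{r-1}$ to its fundamental coweight and to its
simple coroot, we get cocharacters $\varpi_k$ and $\xi_k$ of $T$. They span
lattices $\check P\supset\check Q$. For $\lm\in\check P$, the translation $t_\lm$
is represented by the elements of $H_K$ with expansion in $z^{-\lm}H(\CC[[z]])$.
It acts on roots by $t_\lm\beta=\beta-\lan\beta,\lm\ran\delta$, and it lies in $W$
exactly when $\lm\in\check Q$. For dominant $\lm=\sum v_j\xi_j$ we have
\begin{equation}\label{length}
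\ell(t_\lm)=\tfrac1r\lan2\rho_G,\lm\ran=2\textstyle\sum_jv_j .
\end{equation}
For $\mu\in W_0\varpi_k$ write $t_\mu=\tau w_\mu$, where $w_\mu\in W$ and the
diagram automorphism $\tau$ depends only on $k$.

\subsection{Crystals}\label{cry}

All crystals are crystals for $\g^L$ with classical weights, and the tensor
product rule is that of \cite{K1,N1}. A classical weight is a vector
$\lm=(\lm(i))\in\ZZ^I$, and its level is $\sum a_i\lm(i)$. We use the crystals
$T_\lm$, $B_i=\{b_i(n)\mid n\in\ZZ\}$ and $B_\bi=B_{i_1}\ot\cdots\ot B_{i_n}$.
The element of $T_\lm$ is written $\mathsf t_\lm$. We need the following results
of \cite{K1}.
\begin{enumerate}
\item There is a strict embedding $\Psi_i:B(\infty)\to B(\infty)\ot B_i$ with
$u_\infty\mapsto u_\infty\ot b_i(0)$. The second factor of $\Psi_i(b)$ is
$b_i(-\vep_i^*(b))$, and $\vep_i^*(b)\ge0$. Iteration gives
$\Psi_\bi:B(\infty)\to B(\infty)\ot B_\bi$.
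\item For a reduced word $\bi$ of $w$, the Demazure crystal
$B_w(\infty)=\{\tilde f_{i_1}^{m_1}\cdots\tilde f_{i_n}^{m_n}u_\infty\}$ equals
$\Psi_\bi^{-1}(u_\infty\ot B_\bi)$. These sets increase with $w$ and exhaust
$B(\infty)$.
\item For dominant $\Lm$, the crystal $B(\Lm)$ is the subset
$\{\vep_i^*\le\Lm(i)\text{ for all }i\}$ of $B(\infty)\ot T_\Lm$, with the induced
operators. Its intersection with $B_w(\infty)\ot T_\Lm$ is the crystal of the
Demazure module of extremal weight $w\Lm$.
\end{enumerate}

\begin{df}[cf.\ \cite{KMN,KKM}]\label{dfperf}
A finite crystal $B$ with weights of level 0 is {\it perfect of level $l$} if the
following hold.
\begin{itemize}
\item[(P1)] Its restriction to any $J\subsetneq I$ is the crystal of a
finite-dimensional module.
\item[(P2)] $B\ot B$ is connected.
\item[(P3)] Some weight has multiplicity one and exceeds every other weight by a
non-negative combination of the simple roots with $i\ne0$.
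\item[(P4)] The weight $\vep(b)=(\vep_i(b))_i$ always has level $\ge l$. On the set
of {\it minimal} elements, where the level is $l$, both $\vep$ and $\vp$ are
bijections onto the dominant weights of level $l$.
\end{itemize}
Perfect crystals $B^l$ $(l\ge1)$ form a {\it coherent family with limit}
$(\binf,b_\infty)$ if $\vep(b_\infty)=\vp(b_\infty)=0$, if for each minimal
$b\in B^l$ there is an embedding $T_{\vep(b)}\ot B^l\ot T_{-\vp(b)}\to\binf$
taking $b$ to $b_\infty$, and if the images cover $\binf$.
\end{df}

\subsection{Geometric crystals}\label{gc}

A rational function on a torus is {\it positive} if it is a ratio of non-zero
polynomials with non-negative real coefficients. It is {\it non-negative} if it is
positive or zero. A birational map is {\it bipositive} if it and its inverse have
positive components. Comparing lowest or highest terms, we get:
\begin{equation}\label{limit}
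\text{a finite non-zero limit of a positive function as $a\to0$ or $\infty$ is positive,}
\end{equation}
where $a$ is one of the variables.

Let $g\in G_K$ satisfy $g|_\infty=u\,\gamma(g)$ with $u\in\cU^-$ and
$\gamma(g)\in T$. Following \cite{BK1}, put $\vep_i(g)=\chi_i^-(u)$,
$\gamma_i=\al_i\circ\gamma$, $\vp_i=\vep_i\gamma_i$ and
\begin{equation}\label{e}
e_i^c(g)=x_i\Bigl(\frac{c-1}{\vep_i(g)}\Bigr)\,g\,x_i\Bigl(\frac{c^{-1}-1}{\vp_i(g)}\Bigr).
\end{equation}
For a product we have $\vep_i(gg')=\vep_i(g)+\vep_i(g')/\gamma_i(g)$ and
\begin{equation}\label{prod}
e_i^c(gg')=e_i^{c_1}(g)\,e_i^{c/c_1}(g'),\qquad
c_1=\frac{c\vp_i(g)+\vep_i(g')}{\vp_i(g)+\vep_i(g')}.
\end{equation}
A {\it geometric crystal} is a variety with rational functions $\vep_i,\gamma_i$
and rational $\CC^\times$-actions $e_i^c$ such that $\vep_i\circ e_i^c=\vep_i/c$,
$\gamma_j\circ e_i^c=c^{\lan\al_i^\vee,\al_j\ran}\gamma_j$, and the Verma relations
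hold for each pair $i,j$ of finite type \cite{BK1,KNO1}. It is {\it positive} if
these data are positive in a birational torus chart.

Let $\bi$ be a reduced word of $w$. The following facts are known
\cite{L,BK1,N2}. The variety
$$Z(w)=G_A\cap\cU^-\cap\cI^+w\cI^+$$
embeds as an open subset of the Schubert cell $\cI^+w\cI^+/\cI^+$. The map $y_\bi$
is an open embedding of a torus in $Z(w)$, and a change of reduced word is
bipositive. We have $Y_\bi(c)\in y_\bi(a)T$, where $c\mapsto a$ is an invertible
monomial map. Under \eqref{e}, the torus $\{Y_\bi(c)\}$ is a positive geometric
crystal for the indices which occur in $\bi$. A rational map from a torus to $Z(w)$
is called {\it positive} if it has the form $y_\bi(a)$ with all $a_j$ positive.

Put $\KK=\CC((\epsilon))$, $\cO=\CC[[\epsilon]]$ and $\deg\epsilon=-1$. Let
$\KK_{>0}$ be the set of real series with positive leading coefficient. A positive
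map is defined at all points with coordinates in $\KK_{>0}$, and taking degrees
gives a map of lattices which fixes the origin. This is the
{\it ultra-discretization}. It turns a positive geometric crystal into a crystal for
$\g^L$, the torus $\{Y_\bi(c)\}$ into $B_\bi$, and \eqref{prod} into the tensor
product rule.

\section{Factorization of positive loops}

In this section we fix a closed Weyl chamber $C$ for $W_0$. Let $B=HN$ be the
corresponding $\sigma$-stable Borel subgroup of $G$, and $N^-$ the opposite
unipotent group. Let $\Delta_C$ be the set of real roots of $\g$ whose root
subgroups lie in $N_A$. Dominance, the nodes $j\ne0$ and the $\xi_j$ refer to $C$.
The signs of the roots of $\g$ keep their usual meaning.

\subsection{Gauss decomposition}

Call $n\in G_K$ {\it normalized} if $n|_0\in\cU^+$ and $n|_\infty\in\cU^-$.

\begin{lem}\label{unip}
Let $F\subset G$ be a $\sigma$-stable unipotent subgroup normalized by $H$.
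\begin{enumerate}
\item For $n\in F_{\CC((z))}$ there is a unique $m\in F_A\cap\cU^-$ with
$nm\in\cU^+$.
\item For $n\in F_K$, each of $F_An$ and $nF_A$ contains exactly one normalized
element.
\end{enumerate}
\end{lem}

\begin{proof}
Because of the uniqueness we may forget $\sigma$. For a root subgroup, both claims
amount to splitting a Laurent series into its terms of degree $\ge e$ and $<e$,
where $e$ is $0$ or $1$. The general case follows by induction along a central
series whose quotients are root subgroups.
\end{proof}

Apply the Iwahori decomposition of $\cU^\pm$ with respect to $N^-,H,N$. For
dominant $\lm$, conjugation by $t_\lm$ maps $N^-\cap\cU^+$ into itself, and
conjugation by $t_\lm^{-1}$ does the same for $N\cap\cU^+$. Hence
\begin{equation}\label{cell}
\cI^+t_\lm\cI^+=(N^-\cap\cU^+)\;t_\lm\,(H\cap\cI^+)\;(N\cap\cU^+).
\end{equation}
Let $\lm\in\check Q$ be dominant. Then $Z(t_\lm)$ consists of the $Y\in G_A$ with
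a Gauss decomposition $Y=n\,l\,n'\in N^-_KH_KN_K$ in which $n$ and $n'$ are
normalized and
\begin{equation}\label{l}
l(\infty)=1,\qquad l|_0\in z^{-\lm}H(\CC[[z]]).
\end{equation}
Such a $Y$ is determined by $n$, since $Y\cI^+=n|_0\,t_\lm\cI^+$. Similarly it is
determined by $n'$. If $Y=nln'\in G_A$ only satisfies \eqref{l}, Lemma \ref{unip}
shows that $N_A^-YN_A$ contains exactly one element of $Z(t_\lm)$. We denote it by
$[Y]$.

\subsection{Levi subgroups}

Let $V(\Lm)$ be an integrable highest weight $\g$-module, with highest vector
$u_\Lm$ and contravariant form $(\ ,\ )$. By \cite{KK} it has a weight basis
containing $u_\Lm$ in which all $e_i$ and $f_i$ have non-negative matrices. The
same then holds for the dual basis. Computations in $V(\Lm)$ are made in the
Kac--Moody group, so that an identity in the loop group holds there up to a scalar.

Let $L\subset G$ be a $\sigma$-stable standard Levi subgroup. Let $\Delta_L$ be the
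set of real roots of $L_A$, $\Pi_L$ the simple system of its positive roots, and
$W_L$ its Weyl group. The derived algebra of $\mathrm{Lie}\,L_A$ is a sum of loop
algebras, so that 2.3 and 3.1 apply to it. We write $Z_L(w)$ for its varieties
$Z(w)$.

We say that $v\in W$ is {\it $L$-deep} if $v^{-1}\gamma>0$ for all $\gamma$ in a
sufficiently large finite subset of $\Delta_C\setminus\Delta_L$. For $L=H$ we just
say {\it deep}. Below, $\kappa\in\check Q$ is dominant and orthogonal exactly to
the roots of $L$. For fixed $v$, the elements $vt_\kappa$ $(v\in W_L)$ and
$t_\kappa v$ $(v\in W)$ are $L$-deep when $\kappa$ is large.

Let $\beta\in\Pi_L$. Call $u\in W$ {\it admissible} for $\beta$ if $\beta=u\al_i$
for some $i$ and
$$\{\gamma<0\mid u^{-1}\gamma>0\}\subset\Delta_C\setminus\Delta_L .$$
To find one, take an alcove inside the fundamental alcove of $W_L$ which has
$\beta$ as a wall, and translate it by a large $\kappa$. Define $x_\beta$,
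$y_\beta$, $\bar s_\beta$ by conjugating $x_i$, $y_i$, $\bar s_i$ by $\bar u$.
Positivity in $Z_L(w)$ always refers to these generators.

\begin{lem}\label{levi}
\begin{enumerate}
\item If $v$ is $L$-deep and $v^{-1}\beta>0$, then
$\bar s_\beta\bar v=\overline{s_\beta v}$. In particular $x_\beta$ and $y_\beta$ do
not depend on $u$.
\item Let $Y=y_{\beta_1}(a_1)\cdots y_{\beta_n}(a_n)$ with $\beta_j\in\Pi_L$. For
$L$-deep $v$, the vector $Y\bar vu_\Lm$ and the covector
$(\bar vu_\Lm,Y\,\cdot\,)$ have non-negative coordinates.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By deepness, $v=uv_1$ and $s_\beta v=u(s_iv_1)$, and lengths add in both
products. Moreover $s_iv_1>v_1$. This gives the formula. Two choices of $u$ can
only differ by a rescaling of the parameter of $y_\beta$, and $\bar s_\beta$
detects such a rescaling.

(ii) Suppose that $p=Y\bar vu_\Lm$ is non-negative, and put $p'=y_\beta(a)p$. The
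group $L$ normalizes the unipotent radical of $LB$. Hence, for $L$-deep $v$, both
$p$ and $p'$ are killed by the root vectors of the finitely many $\gamma<0$ with
$u^{-1}\gamma>0$. If $u=s_{j_1}\cdots s_{j_m}$ is reduced, this says that
$\bar s_{j_{q-1}}^{-1}\cdots\bar s_{j_1}^{-1}$ takes $p$ and $p'$ into
$\ker f_{j_q}$ for each $q$.

On each weight space, $\bar s_j^{-1}:\ker f_j\to\ker e_j$ is a divided power of
$e_j$, and its inverse is a divided power of $f_j$. Therefore the vectors
$\bar u^{-1}p$, then $\bar u^{-1}p'=y_i(a)\bar u^{-1}p$, and then $p'$ are
non-negative. Induction on $n$ proves the claim for the vector. For the covector
use $x_\beta$ and the dual basis.
\end{proof}

For $v\in W_L$, let $\dot v$ be the product of the $\bar s_\beta$ along a reduced
word. Let $t=s_{\beta_1}\cdots s_{\beta_n}$ be a reduced expression of a regular
dominant translation in $W_L$, and put $w_j=s_{\beta_1}\cdots s_{\beta_j}$. The
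next two lemmas are versions of the twist and the Chamber Ansatz of
\cite{BFZ,BZ}.

\begin{lem}\label{twist}
The automorphism $Y\mapsto[\dot tY\dot t^{-1}]$ of $Z_L(t)$ is positive.
\end{lem}

\begin{proof}
Let $Y=y_{\beta_1}(a_1)\cdots y_{\beta_n}(a_n)$. Rewrite the last factor as
\begin{equation}\label{yx}
y_\beta(a)=x_\beta(1/a)\,\bar s_\beta\,\beta^\vee(a)\,x_\beta(1/a).
\end{equation}
Move the first $x_\beta$ to the left of all the $y$'s. It commutes with
$y_{\beta'}$ for $\beta'\ne\beta$, and
$$y_\beta(a)x_\beta(b)=x_\beta\bigl(\tfrac b{1+ab}\bigr)\,\beta^\vee(1+ab)^{-1}\,y_\beta\bigl(\tfrac a{1+ab}\bigr).$$
Doing the same with the factors $n-1,\dots,1$, we get $Y\in Xh\dot tN_A$. Here
$X=x_{\beta_n}(b_n)\cdots x_{\beta_1}(b_1)$, and the $b_j$ and $h\in T$ are
positive. We have used that the positive roots made negative by $t$ lie in
$\Delta_C$.

The transposed argument gives $Xh\in N_A^-\dot t^{-1}h'Y'$ with $h'\in T$ and
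$Y'\in Z_L(t)$ positive. Thus $\dot tY\dot t^{-1}\in N_A^-h'Y'N_A$, and $h'=1$ by
\eqref{l}.
\end{proof}

\begin{lem}\label{crit}
Let $Y$ be a dominant rational map from a torus to $Z_L(t)$. Fix $m\ge1$ and
$\kappa$, and put $\eta=\bar t_\kappa u_\Lm$. If the functions
$$R_j=\frac{(\dot t^m\eta,\;Y\dot t^{m-1}\dot w_j\eta)}{(\dot t^m\dot w_j\eta,\;Y\dot t^{m-1}\dot w_j\eta)}$$
are non-negative for all $j$ and all $\Lm$, then $Y$ is positive.
\end{lem}

\begin{proof}
The vector $\eta$ is a highest weight vector for $L_A$. Let $Y=nln'$. By
\eqref{cell}, $Y\dot t^{m-1}\dot w_j\eta$ is a non-zero multiple of
$n|_0\,\dot t^m\dot w_j\eta$. So $R_j=(\dot t^m\eta,\,n|_0\,\dot t^m\dot w_j\eta)$.

Put $Y^\flat=[\dot t^{-m}Y\dot t^m]$. Its first Gauss factor is
$n^\flat=p\,\dot t^{-m}n\dot t^m$ with $p\in(N^-\cap L)_A$. Expanding at $\infty$
we see that $p\in\cU^-$. Hence $R_j=(\eta,\,n^\flat|_0\,\dot w_j\eta)$.

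Write $Y^\flat=y_{\beta_1}(a_1)\cdots y_{\beta_n}(a_n)$, and let $Y^\flat_j$ be the
product of the first $j$ factors. The flag of $Y^\flat$ is that of $n^\flat|_0\,t$.
A gallery of reduced type is determined by its ends, so the flag of $Y_j^\flat$ is
that of $n^\flat|_0\,w_j$. By \eqref{yx},
$$Y_j^\flat\in n^\flat|_0\,\dot w_j\,h_j\,(L\cap\cU^+),\qquad
h_0=1,\quad h_j=s_{\beta_j}(h_{j-1})\,\beta_j^\vee(a_j).$$
Since $(\eta,Y_j^\flat\eta)=1$, the character $t_\kappa\Lm$ takes the value
$R_j^{-1}$ on $h_j$. These characters generate the weight lattice of $\g$, and some
weight takes the value $1$ on $\beta_j^\vee$. Hence each $a_j$ is positive. Now
apply Lemma \ref{twist} $m$ times.
\end{proof}

\subsection{The factorization}

Fix a node $k\ne0$. Let $M$ be the standard Levi subgroup with the single node
$k$, and $L$ the one with all the other nodes. Let
$\lm=\sum v_j\xi_j\in\check Q$ be regular dominant. Then $\lm_M=v_k\xi_k$ and
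$\lm_L=\lm-\lm_M$ are regular dominant for $M$ and $L$.

\begin{pro}\label{fact}
The map $Z_M(t_{\lm_M})\times Z_L(t_{\lm_L})\to Z(t_\lm)$, $(P,Q)\mapsto[PQ]$, is
birational and bipositive.
\end{pro}

\begin{proof}
The groups $N\cap M$ and $N^-\cap L$ commute. So $PQ$ has a Gauss decomposition
whose middle factor satisfies \eqref{l}. Let $Y=[PQ]=nln'$. By the uniqueness in
Lemma \ref{unip} (ii), the projection $N^-\to N^-\cap M$ sends $n$ to the first
Gauss factor of $P$. Likewise $N\to N\cap L$ sends $n'$ to the last Gauss factor of
$Q$. Thus the map is injective, and it is birational by \eqref{length}.

Put $\Delta_{v,v'}(Y)=(\bar vu_\Lm,Y\bar v'u_\Lm)$. We have $Y=pPQp'$, where
$p\in N_A^-$ and $p'\in N_A$ have bounded degree in $z$. Hence, up to a scalar
independent of $v$ and $v'$,
\begin{equation}\label{deep}
\Delta_{v,v'}(Y)=\Delta_{v,v'}(PQ)\qquad\text{for deep }v,v'.
\end{equation}
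If $P$ and $Q$ are positive, the right side is non-negative by Lemma \ref{levi}
(ii). Lemma \ref{crit}, applied to $G$ with $\kappa=0$ and $m$ large, shows that
$Y$ is positive.

Conversely let $Y$ be positive, so that all $\Delta_{v,v'}(Y)$ are non-negative. We
apply Lemma \ref{crit} to $L$ and to $M$, taking first $m$ and then $\kappa$ large.
By Lemma \ref{levi} (i), the vectors occurring in $R_j$ have the form
$\bar vu_\Lm$ with $v$ deep. Recall that $v\Lm+c\delta$ is not a weight of $V(\Lm)$
for $c>0$.

Suppose that $v\in W_Lv'$. The covector $(\bar vu_\Lm,P\,\cdot\,)$ is supported on
the weights $v\Lm+\ZZ_{\ge0}\Pi_M$, and $Q\bar v'u_\Lm$ has weights in
$v\Lm+\ZZ\Pi_L$. The only common weight is $v\Lm$. So
$\Delta_{v,v'}(PQ)=\Delta_{v,v'}(Q)$, and $Q$ is positive by \eqref{deep}.

Suppose next that $v\in W_Mv'$. Put $v''=t_{\lm_L}^{-1}v'$, which is still deep. By
\eqref{cell}, $Q\bar v''u_\Lm$ is a non-zero multiple of a vector in
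$(L\cap\cU^+)\bar v'u_\Lm$. The same comparison of weights gives
$\Delta_{v,v''}(PQ)=c\,\Delta_{v,v'}(P)$ with $c\ne0$ independent of $v$. The factor
$c$ cancels in $R_j$, so $P$ is positive.
\end{proof}

\section{Darboux transformation}

\subsection{The rank one case}

Consider the matrices
\begin{equation}\label{mat}
y_1(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix},\quad
y_0(a)=\begin{pmatrix}1&a/\zeta\\0&1\end{pmatrix},\quad
d=\begin{pmatrix}1&0\\0&1-1/\zeta\end{pmatrix}.
\end{equation}
The following lemma is a form of the classical quotient-difference algorithm.

\begin{lem}\label{qd}
Let $P=y_0(a_1)y_1(a_2)\cdots y_0(a_{2v-1})y_1(a_{2v})$. Then
$y_1(1/a_1)\,d\,P=P'\,d\,y_0(b)$ for some $b$, where $P'$ is a product of the same
form and $P\mapsto P'$ is bipositive.
\end{lem}

\begin{proof}
Put $E(c)=y_1(c)\,d\,y_0(1/c)=\bigl(\begin{smallmatrix}1&1/(c\zeta)\\c&1\end{smallmatrix}\bigr)$.
Then
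\begin{align*}
E(c)y_1(a)&=y_0(a')E(c'),& c'&=c+a,& a'&=a/(cc'),\\
E(c)y_0(a)&=y_1(a')E(c'),& 1/c'&=1/c+a,& a'&=acc'.
\end{align*}
Both substitutions are bipositive, since $1/c=1/c'+a'$ in the first and $c=c'+a'$
in the second. The product $y_1(1/a_1)dP$ begins with $E(1/a_1)$. Move this factor
to the right end and expand it there.
\end{proof}

\subsection{The general case}

Let $r_k$ be the size of the orbit $k$. For $s\in\CC^\times$ put
$\zeta=(z/s)^{r/r_k}$. Let $d_{\varpi_k}\in H_K$ be the element on which the chosen
simple root of $G$ in the orbit $k$ takes the value $(1-1/\zeta)^{-1}$, and the
simple roots in other orbits take the value $1$. Let $v_{\varpi_k}$ be the highest
vector of the corresponding fundamental module of the simply connected cover of
$G$. For $\mu=w\varpi_k$ with $w\in W_0$, put $d_\mu=w(d_{\varpi_k})$ and
$v_\mu=\bar wv_{\varpi_k}$.

\begin{thm}\label{darb}
One can choose $s$ for each node $k$ so that the following hold for all
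$\mu\in W_0\varpi_k$.
\begin{enumerate}
\item Let $C$ contain $\mu$, and let $\lm\in\check Q$ lie in the interior of $C$.
There is a bipositive map $D$ from $Z(t_\lm)$ to itself with
$D(Y)\in N_A^-\,d_\mu Y\,B_K$.
\item There is a unique $\dot\tau\in G_A$ which conjugates $x_i(a),y_i(a)$ to
$x_{\tau i}(a),y_{\tau i}(a)$ for all $i$. It satisfies
$\dot\tau\bar w_\mu d_\mu|_0\in H\cap\cU^+$.
\item For every word $\bj$, the matrix coefficient $(v_\mu,y_\bj(a)v_\mu)$ is a
polynomial in $s/z$ whose coefficients are non-negative functions of $a$.
\item $\iota(d_\mu)=d_{-\mu}$. The right side belongs to the node $k^*$ with
$-\mu\in W_0\varpi_{k^*}$.
\end{enumerate}
\end{thm}

\begin{proof}
Assume first that $\g$ is not of type $A_{2n}^{(2)}$. Take $C\ni\mu$, and take
$M,L$ as in 3.3. The derived algebra of $\mathrm{Lie}\,M_A$ is
$\mathfrak{sl}_2[z^{\pm r/r_k}]$. We have $\Pi_M=\{\beta_0,\beta_1\}$ with
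$\beta_1,-\beta_0\in\Delta_C$. After conjugation by a diagonal matrix,
$y_{\beta_1}$ and $y_{\beta_0}$ take the form \eqref{mat} for a unique scalar
multiple $\zeta$ of $z^{r/r_k}$. By Lemma \ref{levi} (i),
\begin{equation}\label{zeta}
\bar t_{\lm+\xi_k}\bar t_\lm^{\,-1}=\bar s_{\beta_0}\bar s_{\beta_1}=\mathrm{diag}(1/\zeta,\zeta)
\qquad\text{for deep }t_\lm .
\end{equation}

If $\lan\al_i,\lm\ran>0$, then $t_\lm=t's_i$ and $t_{s_i\lm}=s_it'$ with lengths
adding. So $\bar s_i\bar t_\lm\bar s_i^{-1}=\bar t_{s_i\lm}$. It follows that
$\lm\mapsto\bar t_\lm$ is $W_0$-equivariant on regular $\lm$, as a map to the
simply connected loop group. By \eqref{zeta}, $\zeta$ is then independent of $C$.
We choose $s$ to give this $\zeta$. Since $\iota(\bar t_\lm)=\bar t_{-\lm}$,
formula \eqref{zeta} also proves (iv).

(i) Write $Y=[PQ]$ by Proposition \ref{fact}, and put $D(Y)=[P'Q]$ with $P'$ as in
Lemma \ref{qd}. This map is bipositive. The element $d_\mu$ acts on $M$ as $d$ and
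commutes with $L$. Moreover $y_{\beta_0}$ lies in the unipotent radical of $LB$.
Hence $P'Q\in N_A^-d_\mu PQB_K$. The claim follows, because
$d_\mu N_A^-d_\mu^{-1}\subset N_A^-$.

(iii) For $Y=[PQ]$, the coefficient $(v_\mu,Yv_\mu)$ is the $(1,1)$ entry of $P$.
This settles the reduced words of $t_\lm$. A reduced word of $t_\lm$ contains
every index, so every word is a subword of a reduced word of some $t_{m\lm}$. Let
the extra parameters tend to $0$ and use \eqref{limit}.

(ii) Let $\phi$ be conjugation by $\bar w_\mu$ followed by the diagram
automorphism $\tau$. Let $u$ be admissible for $\beta=u\al_i$. Lengths add in
$w_\mu u$, so that
$$\phi(y_\beta)=\bar u'\,y_{\tau i}\,\bar u'^{-1},\qquad u'=t_\mu u\tau^{-1},$$
and similarly for $x_\beta$. If $\beta\in\Pi_L$, then $u'$ is again admissible for
$\beta$. So $\phi$ fixes $x_\beta$ and $y_\beta$.

If $\beta\in\Pi_M$, choose $u$ to be $M$-deep. The element $s_{\beta_0}t_\mu$
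exchanges $\beta_0$ and $\beta_1$. So $u''=s_{\beta_0}u'$ is admissible for the
other root, and $\bar u'=\bar s_{\beta_0}\bar u''$ by Lemma \ref{levi} (i). Hence
$\phi$ acts on $M$ as conjugation by
$$\bar s_{\beta_0}\begin{pmatrix}0&1/\zeta\\1&0\end{pmatrix}=\begin{pmatrix}1/\zeta&0\\0&-1\end{pmatrix}.$$
Let $d^0\in H_A$ be the leading term of $d_\mu|_0$. We have shown that $\phi$ and
conjugation by $(d^0)^{-1}$ agree on generators of the loop algebra. So
$\dot\tau=(\bar w_\mu d^0)^{-1}$ has the required properties. It is unique because
$G$ is adjoint.

Finally let $\g$ be of type $A_{2n}^{(2)}$. Then $g(z)\mapsto\sigma g(-z)$ is the
diagram automorphism of $A_{2n}^{(1)}$ which fixes the node $0$. The element $d_\mu$
is the product of two elements $d_{\mu'}$ and $d_{\sigma\mu'}$ for $A_{2n}^{(1)}$,
which this automorphism exchanges. Up to a positive rescaling of $a$, each $y_i(a)$
unfolds to
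$$y_0(a),\qquad y_i(a)y_{2n+1-i}(a)\qquad\text{or}\qquad y_n(a)y_{n+1}(2a)y_n(a).$$
Reduced words unfold to reduced words. The fixed points in an unfolded chart are
exactly the points with parameters of this form.

Thus (ii)--(iv) are inherited from $A_{2n}^{(1)}$. For (i), compose the two maps
$D$ of $A_{2n}^{(1)}$. By 3.1 the composite is characterized by
$D(Y)\in N_A^-d_\mu YB_K$. So it commutes with the automorphism and restricts to a
bipositive map of the fixed locus. The factor in $N_A^-$ is unique, hence fixed.
\end{proof}

\section{Affine geometric crystals}

From now on $s$ is chosen as in Theorem \ref{darb}.

\subsection{Charts}

Put $O=\CC[[z-s]]$. Let $o$ be the base point of the affine Grassmannian
$G(\CC((z-s)))/G(O)$, and set
$$p_\mu=d_\mu o,\qquad X_k=G(O)\,p_\mu .$$
The orbit $X_k$ does not depend on $\mu$. It is an affine bundle over a flag
variety, and its dimension is $\ell(t_\mu)$ by \eqref{length}. If $\mu\in C$, then
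$B(O)$ fixes $p_\mu$.

\begin{df}
Let $\cX_k$ be the set of $g\in G_K$ which are regular on
$\CC^\times\setminus\{z^r=s^r\}$ and satisfy
$$g\,o\in X_k,\qquad g|_\infty\in\cI^-,\qquad g|_0\in\cU^+\dot\tau^{-1}.$$
For $g\in\cX_k$ put $\theta_i(g)=\chi_i^+(g|_0\,\dot\tau)$.
\end{df}

If $g,g'\in\cX_k$ and $go=g'o$, then $g^{-1}g'\in G_A\cap\cI^-\cap\cU^+=\{1\}$. So
$\cX_k$ injects into $X_k$. The set $\cX_k$ is stable under \eqref{e}, and
$\iota(\cX_k)=\cX_{k^*}$. Let $N_\mu\subset G$ be the unipotent group generated by
the roots which are positive on $\mu$.

\begin{pro}\label{chart}
Let $\bi$ be a reduced word of $w_\mu$ and $Y=Y_\bi(c)$.
\begin{enumerate}
\item There is a unique $Y'\in(N_\mu)_A\cap\cU^-$ with $g=Yd_\mu Y'\in\cX_k$. It
satisfies $go=Yp_\mu$ and $g|_0\,t_\mu\cI^+=Y\cI^+$.
\item The map $c\mapsto Yp_\mu$ is birational onto $X_k$.
\item We have $\gamma(g)=\gamma(Y)$. If $\lan\al_i,\mu\ran\ge0$, then
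$\vep_i(g)=\vep_i(Y)\ne0$, and $Y\mapsto g$ commutes with $e_i^c$.
\item If $\lan\al_{\tau i},\mu\ran<0$, then $\bi$ may be chosen with $i_1=i$, and in
that case $\theta_i(g)=c_1$.
\end{enumerate}
\end{pro}

\begin{proof}
By \eqref{Y}, $Y=u_1\bar w_\mu u_2$ with $u_1\in\cU^+$ and
$u_2\in\cU^+\cap w_\mu^{-1}\cU^-w_\mu\subset(N_\mu)_A$. By Theorem \ref{darb} (ii),
\begin{equation}\label{g0}
g|_0=u_1\dot\tau^{-1}h\,m,\qquad h\in H\cap\cU^+,\quad m=(d_\mu^{-1}u_2d_\mu)|_0\,Y'.
\end{equation}
By Lemma \ref{unip} (i), exactly one $Y'$ gives $m\in\cU^+$. Then
$t_\mu^{-1}mt_\mu\in\cU^+$, and (i) follows. In particular $go$ determines $Y$, and
(ii) follows by counting dimensions.

If $\lan\al_i,\mu\ran\ge0$, then $\chi_i^-$ vanishes on $d_\mu|_\infty$ and on $Y'$,
and $x_i(a)$ fixes $p_\mu$. This gives (iii), apart from $\vep_i\ne0$. To see that,
choose $\mu$ with $\lan\al_i,\mu\ran>0$; then $w_\mu s_i<w_\mu$, so $i$ occurs in
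$\bi$.

In (iv) we have $w_\mu^{-1}\al_i<0$ and $\chi^+_{\tau i}(m)=0$. By \eqref{g0} and
\eqref{Y}, $\theta_i(g)=\chi_i^+(u_1)=c_1$.
\end{proof}

We identify $\cX_k$ with $X_k$ birationally and call $c\mapsto g$ the {\it left
chart} at $\mu$. Applying $\iota$ to the left chart of $\cX_{k^*}$ at $-\mu$, we get
the {\it right chart} at $\mu$:
$$g=n\,d_\mu\,Y_{\tau\bi}(c),\qquad n\in(N_{-\mu})_A\cap\cU^- .$$

\subsection{Positivity}

\begin{pro}\label{mult}
Let $\mu\in C$, and let $\lm\in\check Q$ be regular with $\lm-\mu\in C$. Give
$\cX_k$ the right chart at $\mu$. There is a bipositive map
$$\cX_k\times Z(\tau t_{\lm-\mu})\to Z(t_\lm),\qquad(g,Y^{(1)})\mapsto Y^{(2)},$$
such that $gY^{(1)}\in Y^{(2)}B_K$ and $go=Y^{(2)}p_\mu$.
\end{pro}

\begin{proof}
Let $g=nd_\mu Y_{\tau\bi}(c)$. Lengths add in
$t_\lm=(t_\mu\tau^{-1})(\tau t_{\lm-\mu})$. So $Y_{\tau\bi}(c)Y^{(1)}\in YT$ with
$Y\in Z(t_\lm)$, and the change of coordinates is monomial and invertible. Put
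$Y^{(2)}=D(Y)$.

Let $n_1$ and $n_2$ be the first Gauss factors of $Y$ and $Y^{(2)}$. That of
$gY^{(1)}$ is $nd_\mu n_1d_\mu^{-1}$, which lies in $N_A^-n_2$. The expansions of
$gY^{(1)}$ lie in $\cI^-$ and in $\cI^+t_{\lm-\mu}\cI^+$. So this factor is
normalized by \eqref{cell}, and it equals $n_2$. This proves
$gY^{(1)}\in Y^{(2)}B_K$.

The Gauss factors of a generic element of $Z(t_\lm)$ are regular at $s$, because
$1$ lies in the closure of $Z(t_\lm)$. Hence
$Y^{(2)}p_\mu=n_2d_\mu o=nd_\mu n_1o=go$.
\end{proof}

\begin{thm}\label{geom}
All left and right charts of $X_k$ are related by bipositive maps. With \eqref{e},
$X_k$ is a positive $\g$-geometric crystal, and the $\theta_i$ are positive. The
left chart at $\mu$ is an isomorphism of geometric crystals for the indices $i$
with $\lan\al_i,\mu\ran\ge0$. Moreover, for any word $\bj$ and any
$\nu\in W_0\varpi_k$,
\begin{equation}\label{pos}
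\text{if the map $a\mapsto y_\bj(a)p_\nu$ is dominant, then it is positive.}
\end{equation}
\end{thm}

\begin{proof}
Fix $\mu$. We prove \eqref{pos} with respect to the right chart at $\mu$. For
$\nu=\mu$ and a reduced word of $t_\lm$, it holds by Proposition \ref{mult}. Any
word is a subword of such a word. Let the extra parameters tend to $0$ one at a
time. By dominance each coordinate has a finite non-zero limit, so \eqref{limit}
settles the case $\nu=\mu$.

If $\lan\al_i,\nu\ran\ge0$, then \eqref{yx} gives
\begin{equation}\label{step}
\lim_{a\to\infty}y_i(a)p_\nu=p_{s_i\nu}.
\end{equation}
So \eqref{pos} for $\nu$ implies \eqref{pos} for $s_i\nu$. Such steps lead from
$\mu$ to any $w\mu$ with $w\in W_0$. Indeed, for deep $t_\lm$ the positive roots
made negative by $wt_\lm$ lie in $\Delta_C$, and we read a reduced word of $wt_\lm$
from the right. This proves \eqref{pos}.

Thus the map from any left chart to any right chart is positive. Applying $\iota$,
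so is the map from any right chart to any left chart. Hence all the changes of
charts are bipositive.

The remaining assertions involve one index, or two indices of finite type. Two such
simple roots lie in a common $\Delta_C$. So each assertion can be checked in a
suitable chart, where it follows from Proposition \ref{chart} and 2.3.
\end{proof}

\subsection{The fundamental module}

Let $W_k$ be the $k$-th fundamental module of \cite{K3} at $q=1$. It is
finite-dimensional, and its weights lie in the convex hull of the extremal ones.
The extremal weight spaces are spanned by vectors $u_\mu$ $(\mu\in W_0\varpi_k)$,
and $\bar s_iu_\mu=u_{s_i\mu}$ whenever $\lan\al_i,\mu\ran\ge0$.

\begin{pro}\label{fund}
There is a morphism $X_k\to\mathbb P(W_k)$ which sends $Y_\bi(c)p_\mu$ to the line
of $Y_\bi(c)u_\mu$ for all $\mu$.
\end{pro}

\begin{proof}
In type $A_{2n}^{(2)}$, both $X_k$ and $W_k$ are restricted from $A_{2n}^{(1)}$, so
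we exclude this type. The variety $X_k$ is homogeneous and simply connected. It is
therefore enough to show that the stabilizer
$\mathfrak b_A\oplus d_\mu\mathfrak n_A^-d_\mu^{-1}$ of $p_\mu$ in the loop algebra
preserves the line of $u_\mu$.

By weights, $\mathfrak b_A$ preserves this line and
$(\mathfrak n^-\cap\mathfrak l)_A$ kills it. The loop algebra of $M$ generates a
two-dimensional module from $u_\mu$, so it acts there by evaluation at some value
of $\zeta$. We have $\bar t_\lm u_\mu=u_\mu$ for dominant $\lm$, so this value is
$1$ by \eqref{zeta}. Hence $d_\mu(\mathfrak n^-\cap\mathfrak m)_Ad_\mu^{-1}$ kills
$u_\mu$. These subalgebras generate the stabilizer.
\end{proof}

\section{Ultra-discretization}

Let $\binf$ be the ultra-discretization of $X_k$, and $b_\infty$ its origin. We keep
the symbols $\theta_i$ for the ultra-discretized functions. The functions $\vep_i$,
$\vp_i$ and $\theta_i$ vanish at $b_\infty$.

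\begin{ex}
For $\widehat{\mathfrak{sl}}_2$ we have $X_1=\mathbb P^1$ and
$g=\bigl(\begin{smallmatrix}c&1/z\\1&1/c\end{smallmatrix}\bigr)$, with
$\vep_1=\theta_1=1/c$ and $\vep_0=\theta_0=c$. Putting $n=-\deg c$, we recover the
crystal $\{(n)\mid n\in\ZZ\}$ of \cite{N1}.
\end{ex}

\subsection{Exchange relations}

\begin{pro}\label{exch}
\begin{enumerate}
\item There is an isomorphism $B_i\ot\binf\cong\binf\ot B_{\tau i}$ which preserves
the origin and has the form
$$b_i(-n)\ot b\mapsto b'\ot b_{\tau i}(-\max(n,\theta_i(b))).$$
\item For $\lm$ of level $0$ there is an isomorphism
$T_\lm\ot\binf\ot T_{-\tau\lm}\cong\binf$ which adds $\lm(i)$ to $\theta_i$.
\end{enumerate}
\end{pro}

\begin{proof}
(i) For $g\in\cX_k$, define $c'$ and $g'$ by
\begin{equation}\label{pass}
Y_i(c)\,g=g'\,Y_{\tau i}(c'),\qquad 1/c'=1/c+\theta_i(g).
\end{equation}
If $g|_0=u\dot\tau^{-1}$, then \eqref{Y} gives
$$g'|_0\,\dot\tau=x_i(c)\,\bar s_i\,\bigl(x_i(1/c)\,u\,x_i(-1/c')\bigr)\,\bar s_i^{-1}\,x_i(-c').$$
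The bracket lies in $\ker\chi_i^+$, which is normalized by $\bar s_i$. So
$g'\in\cX_k$. Since $g'o=Y_i(c)go$, the map $(c,g)\mapsto(g',c')$ is positive by
Theorem \ref{geom}. Its inverse is positive by $\iota$. It respects the geometric
crystal structures by \eqref{prod}.

(ii) For $h\in T$, the map $g\mapsto hg\,\tau(h)^{-1}$ preserves $\cX_k$ and
multiplies $\theta_i$ by $\al_i(h)$. It sends $Yp_\mu$ to $hYh^{-1}p_\mu$, so it is
monomial in a left chart. Take $\deg\al_i(h)=\lm(i)$.
\end{proof}

\begin{lem}\label{absorb}
For each $b\in\binf$ there is $\mu\in W_0\varpi_k$ with the following property. For
a reduced word $\bi$ of $w_\mu$, the isomorphism
$B_\bi\ot\binf\cong\binf\ot B_{\tau\bi}$ sends $0\ot b$ into
$b_\infty\ot B_{\tau\bi}$.
\end{lem}

\begin{proof}
Lift $b$ to a point $x=Yp_\nu$, where $\nu\in C$ and $Y$ is a word with parameters
in $\KK_{>0}$. We first show that $x$ is an $\cO$-point of $X_k$.

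Give $\KK(z)$ the Gauss valuation, whose residue field is $K$. The flag $YB$ has a
reduction in $(G/B)(K)$. This reduction is $\sigma$-equivariant, so its Bruhat cell
is indexed by some $w\in W_0$, and it lies in $wN^-B/B$. Put $\mu=w\nu$. Then the
coordinate $\Delta=(v_\mu,Yv_\nu)$ of $Yv_\nu$ has maximal Gauss norm among all
coordinates.

Apply Theorem \ref{darb} (iii) and take leading terms along a chain of steps
\eqref{step} from $\mu$ to $\nu$. This shows that $\Delta$ is a monomial times a
polynomial in $s/z$ with coefficients in $\KK_{>0}\cup\{0\}$. Hence there is no
cancellation in $\Delta(s)$, and its norm is the Gauss norm of $\Delta$. So the
Taylor coefficients of $Yv_\nu/\Delta$ at $s$ lie in $\cO$.

Let $F\subset G$ be the unipotent radical opposite to the stabilizer of the line of
$v_\mu$. The orbit map $F\to Fv_\mu$ is a closed embedding. Hence
$Yv_\nu/\Delta=fv_\mu$ with $f\in F(\cO[[z-s]])$, and $x=fp_\mu$. Thus $x$ has a
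reduction $\bar x\in F(O)p_\mu$, and $p_\mu$ lies in the closure of $T\bar x$.

The set of $y\in X_k$ for which $Z(w_\mu)y$ is dense is open and $T$-stable. It
contains $p_\mu$, hence also $\bar x$. So for generic real $c_j>0$, the coordinates
of a fixed chart are regular and non-zero at $Y_\bi(c)\bar x$. They have degree $0$
at $Y_\bi(c)x$, which is the assertion.
\end{proof}

\subsection{Crystal $B(\infty)$}

\begin{thm}\label{iso}
There is an isomorphism $\Phi:B(\infty)\to B(\infty)\ot\binf$ with
$\Phi(u_\infty)=u_\infty\ot b_\infty$. If $\Phi(\beta)=\beta'\ot b$, then
\begin{equation}\label{star}
\vep^*_{\tau i}(\beta)=\max(\vep_i^*(\beta'),\theta_i(b)).
\end{equation}
Moreover,
\begin{equation}\label{adm}
\Phi^{-1}(u_\infty\ot\binf)=\bigcup_{\mu\in W_0\varpi_k}B_{t_\mu\tau^{-1}}(\infty).
\end{equation}
\end{thm}

\begin{proof}
The first part follows the method of Kashiwara and Saito \cite{KS}. Put
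$\mathbf B=B(\infty)\ot\binf$ and $\mathbf u=u_\infty\ot b_\infty$. Composing
$\Psi_i$ with Proposition \ref{exch} (i), we get strict embeddings
$\Psi'_{\tau i}:\mathbf B\to\mathbf B\ot B_{\tau i}$. The last factor of
$\Psi'_{\tau i}(\beta'\ot b)$ is $b_{\tau i}(-n)$, where $n\ge0$ is the right side of
\eqref{star}. Their iterates $\Psi'_\bj$ send $\mathbf u$ to $\mathbf u\ot0$.

Both $u_\infty$ and $\mathbf u$ have $\vep_i=\vp_i=0$ and are killed by all $\eit$.
Take a monomial in the $\eit,\fit$. Choose $\bj$ so that $\Psi_\bj$ sends all the
elements met in applying it to $u_\infty$ into $u_\infty\ot B_\bj$. Then the monomial
has the same effect on $u_\infty\ot0$ and on $\mathbf u\ot0$. Hence
$u_\infty\mapsto\mathbf u$ extends to a strict embedding $\Phi$. It intertwines
$\Psi_i$ and $\Psi'_i$, which gives \eqref{star}.

Let $\mathbf b\in\mathbf B$. Some $\Psi'_\bj$ reduces its first factor to $u_\infty$.
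By Lemma \ref{absorb}, after lengthening $\bj$ we have
$\Psi'_\bj(\mathbf b)=\mathbf u\ot\eta$. All entries of $\eta$ are $\le0$. If
$\eta\ne0$, let $i$ be the index of its leftmost non-zero entry. Then
$\vep_i(\eta)>0$, so $\eit$ raises an entry of $\eta$, and the entries remain $\le0$.
By induction $\mathbf b$ is connected to $\mathbf u$. Thus $\Phi$ is surjective.

Lemma \ref{absorb} and 2.2 (ii) give the inclusion $\subset$ in \eqref{adm}.
Conversely let $\beta\in B_{t_\mu\tau^{-1}}(\infty)$, and let $\bi$ be a reduced word
of $w_\mu$. Then $\Psi_{\tau\bi}(\beta)=u_\infty\ot\eta$. Here $\eta$ is obtained from
$0$ by operators $\fit$, each applied to an element with $\vep_i\ge0$. Lift $\eta$ to
a point $Y$ by applying the corresponding $e_i^\epsilon$ to $Y_{\tau\bi}(1,\dots,1)$.
In \eqref{e} the left factors then have parameters in $\cO$. So
$q=Y\dot\tau\cI^+$ is an $\cO$-point of the Schubert cell of $t_\mu$.

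Take $g'\in\cX_k$ with generic positive real coordinates, and write
$g'Y=Y_\bi(c)g$ by \eqref{pass}. Then $Y_\bi(c)\cI^+=g'|_0\,q$. Consider the points
$y$ of the cell of $t_\mu$ for which $g'\mapsto g'|_0\,y$ is dominant onto the cell
of $w_\mu$. They form an open $T$-stable set, which contains $t_\mu\cI^+$ by
Proposition \ref{chart} (i). Since $T$ contracts the cell to this point, the set is
the whole cell. In particular it contains the reduction of $q$.

Therefore all $c_j$ have degree $0$. This means that $b_\infty\ot\eta$ corresponds to
an element $0\ot b$ of $B_\bi\ot\binf$. Hence $\Phi(\beta)=u_\infty\ot b$.
\end{proof}

\subsection{Perfect crystals}

The functions $\theta_i$ play the role of the decoration of \cite{BK2}. For a
dominant weight $\Lm$ of level $l$, put
$$B^l=T_{-\Lm}\ot\{b\in\binf\mid\theta_i(b)\le\Lm(i)\text{ for all }i\}\ot T_{\tau\Lm},$$
with the induced operators. By Proposition \ref{exch} (ii), this crystal depends only
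on $l$ and $k$.

\begin{thm}\label{perf}
We have $B(\tau\Lm)\cong B(\Lm)\ot B^l$ for every dominant $\Lm$ of level $l\ge1$.
The crystal $B^l$ is perfect of level $l$, and $\{B^l\}$ is a coherent family with
limit $(\binf,b_\infty)$.
\end{thm}

\begin{proof}
The isomorphism follows from \eqref{star} and 2.2 (iii). By \eqref{adm} it identifies
$u_\Lm\ot B^l$ with a finite union of Demazure crystals, so $B^l$ is finite.

(P1) By \eqref{e},
$$\theta_j(e_i^cg)=\theta_j(g)+\delta_{i,j}\frac{c-1}{\vep_i(g)}+\delta_{i,\tau j}\frac{c^{-1}-1}{\vp_i(g)}.$$
Take $c$ with a generic leading coefficient. We see that along an $i$-string of
$\binf$, the function $\theta_j$ is the maximum of a constant (possibly $-\infty$),
of $-\vep_i$ if $j=i$, and of $-\vp_i$ if $\tau j=i$. So on a string which meets
$B^l$, this subset is cut out by the non-negativity of its own functions $\vep_i$ and
$\vp_i$. Hence these functions measure the strings of $B^l$, and
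$B(0)\ot B^l\cong B^l$.

Let $S$ be a $J$-component of $B(\Lm)$ and $S^\vee$ its dual. Then $S\ot B^l$, and
hence $S^\vee\ot S\ot B^l$, is the $J$-crystal of a finite-dimensional module. The
latter contains $B(0)\ot B^l$ as a union of components.

(P2) The crystal $B(\Lm)\ot B^l\ot B^l$ is isomorphic to $B(\tau^2\Lm)$. So each
element $u_\Lm\ot b\ot b'$ is joined to the highest element by operators $\eit$, and
these act on $b\ot b'$.

(P3) Take $\Lm=l\Lm_0$. The weights $t_\mu\tau^{-1}(\tau\Lm)$ form one $W_0$-orbit.
So the union in \eqref{adm} gives the single Demazure crystal whose extremal weight
is antidominant for $W_0$. Its extremal vector is killed by the positive root vectors
whose classical part is negative or zero. By the PBW theorem, its classical weight is
the lowest one and has multiplicity one. Now apply the longest element of $W_0$.

(P4) If $\vep(b)$ has level $\le l$, add a multiple of $\Lm_0$ to it to get a weight
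$\Lm$ of level $l$. Then $u_\Lm\ot b$ is killed by all $\eit$. Hence
$b=\mathsf t_{-\Lm}\ot b_\infty\ot\mathsf t_{\tau\Lm}$, and so $\vep(b)=\Lm$ and
$\vp(b)=\tau\Lm$. Every dominant $\Lm$ of level $l$ occurs in this way.

This description of the minimal elements also gives the embeddings required in
Definition \ref{dfperf}. Their images are the sets $\{\theta_i\le\Lm(i)\}$, which
cover $\binf$.
\end{proof}

\noindent{\sl Remark.}
It follows that the cardinality of
$\bigcup_\mu B_{t_\mu\tau^{-1}}(\tau\Lm)$ depends only on the level of $\Lm$. This
is a bijective counterpart, for fundamental coweights, of the coherence conjecture
of Pappas and Rapoport, which was proved by Zhu \cite{Z}.

\section{Paths and $R$ maps}

\subsection{Path realization of the level 0 part}

For $\lm$ of level $0$, let $b(\lm)\in\binf$ be the image of
$\mathsf t_\lm\ot b_\infty\ot\mathsf t_{-\tau\lm}$ in Proposition \ref{exch} (ii). Set
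$$\mathcal P_\lm=\{(p_j)_{j\in\ZZ}\mid p_j\in\binf,\ \ p_j=b_\infty\ (j\ll0),\ \ p_j=b(\tau^j\lm)\ (j\gg0)\}.$$
We make $\mathcal P_\lm$ a crystal by identifying a path with
$$u_\infty\ot p_{-m}\ot\cdots\ot p_{m-1}\ot\mathsf t_{\tau^m\lm}\ot u_{-\infty}\qquad(m\gg0).$$
Let $B(U'a_\lm)$ be the crystal of the summand $U'_q(\g^L)a_\lm$ of the modified
quantum algebra. For $\widehat{\mathfrak{sl}}_2$ the next theorem is the path
realization of \cite{N1}.

\begin{thm}\label{path}
For every affine type, every node $k\ne0$ and every $\lm$ of level $0$, we have
$B(U'a_\lm)\cong\mathcal P_\lm$.
\end{thm}

\begin{proof}
By \cite{K2}, $B(U'a_\lm)\cong B(\infty)\ot T_\lm\ot B(-\infty)$. Iterate $\Phi$ on the
first factor. On an element $u_\infty\ot b_\infty\ot p$, no $\fit$ acts on
$u_\infty$. So each element of $B(\infty)$ lands in $u_\infty\ot\binf^{\ot m}$ for
large $m$. This identifies $B(\infty)$ with the set of left halves of paths.

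The map $\iota:X_{k^*}\to X_k$ is bipositive. It exchanges $\vep_i$ with $\vp_i$, and
$e_i^c$ with $e_i^{1/c}$. So the dual of Theorem \ref{iso} for $k^*$ reads
$B(-\infty)\cong\binf\ot B(-\infty)$. Iterate this in the same way, and move $T_\lm$
to the right by $T_\lm\ot\binf\cong\binf\ot T_{\tau\lm}$.
\end{proof}

\subsection{Birational $R$ maps}

For $h\in\widetilde T$ we have $h\,\tau(h)^{-1}\in T$. So
$\cX_k(h)=h\,\cX_k\,\tau(h)^{-1}$ is a subset of $G_K$. It is defined by the same
conditions as $\cX_k$, with the point $s$ rescaled by $h$. We give it the charts of
$\cX_k$. If $\deg\al_i(h)=-\Lm(i)$, its ultra-discretization is
$T_{-\Lm}\ot\binf\ot T_{\tau\Lm}$. The crystal $B^l$, now written $B^{k,l}$, is the
subset where all $\theta_i\le0$.

\begin{thm}\label{R}
Let $k,k'\ne0$ be any nodes. For generic $h$, $h'$, $g_1\in\cX_k(h)$ and
$g_2\in\cX_{k'}(h')$ there are unique $g_2'\in\cX_{k'}(h')$ and $g_1'\in\cX_k(h)$ with
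$$g_1g_2=g_2'g_1'.$$
The map $R(g_1,g_2)=(g_2',g_1')$ is a bipositive isomorphism of geometric crystals,
where $h$ and $h'$ count as variables. These maps satisfy the Yang--Baxter equation.
Their ultra-discretizations restrict to isomorphisms
$B^{k,l}\ot B^{k',l'}\cong B^{k',l'}\ot B^{k,l}$.
\end{thm}

\begin{proof}
The singular sets of $g_1$ and $g_2$ in $\CC^\times$ are disjoint. Let $o'$ and
$p'_\nu$ be the points of 5.1 at the singularity of $g_2$. The equation forces
$g_2'o'=g_1g_2o'$, which determines $g_2'$. Then $g_1'=g_2'^{-1}g_1g_2$ satisfies the
conditions defining $\cX_k(h)$, because the elements $\dot\tau$ of the two nodes
commute.

In the same way, a product of three factors in a given order determines the factors.
This proves the Yang--Baxter equation. By \eqref{prod}, $R$ respects the geometric
crystal structures. Expanding at $0$, we see that it preserves
$\sum_i(\theta_i(g_1)+\theta_i(g_2))$. So only positivity remains.

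Let $\mu,\nu\in C$ belong to the nodes $k,k'$. Write $g_2o'=Y^{(1)}p'_\nu$ with
$Y^{(1)}\in Z(\tau t_{\lm-\mu})$. Conjugation by $\widetilde T$ only rescales the
parameters of words. So Proposition \ref{mult} gives a positive $Y^{(2)}$ with
$g_1Y^{(1)}\in Y^{(2)}B_K$. The factor in $B_K$ is regular at the singularity of
$g_2$, and hence it fixes $p'_\nu$. Therefore $g_2'o'=Y^{(2)}p'_\nu$, which is positive
by \eqref{pos}.

For large $\lm$, a reduced word of $\tau t_{\lm-\mu}$ contains one of $w_\nu$ as a
subword. By \eqref{limit} we may then specialize $Y^{(1)}$ to the left chart at $\nu$.
Thus $g_2'$ is positive. Applying $\iota$, so is $g_1'$. The inverse of $R$ is a map of
the same kind, which completes the proof.
\end{proof}

\begin{thebibliography}{KNO2}
\bibitem[BN]{BN} J.~Beck and H.~Nakajima, Crystal bases and two-sided cells of quantum affine algebras, Duke Math. J. 123 (2004).
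\bibitem[BFZ]{BFZ} A.~Berenstein, S.~Fomin and A.~Zelevinsky, Parametrizations of canonical bases and totally positive matrices, Adv. Math. 122 (1996).
\bibitem[BK1]{BK1} A.~Berenstein and D.~Kazhdan, Geometric and unipotent crystals, Geom. Funct. Anal., Special Volume (2000).
\bibitem[BK2]{BK2} A.~Berenstein and D.~Kazhdan, Geometric and unipotent crystals II, Contemp. Math. 433 (2007).
\bibitem[BZ]{BZ} A.~Berenstein and A.~Zelevinsky, Total positivity in Schubert varieties, Comment. Math. Helv. 72 (1997).
\bibitem[D]{D} Decoration functions for affine geometric crystals associated to cominuscule representations, arXiv:2612.08517.
\bibitem[FKR]{FKR} M.~Finkelberg, A.~Kuznetsov and L.~Rybnikov, Towards a cluster structure on trigonometric zastava, Selecta Math. 24 (2018).
\bibitem[F1]{F1} G.~Frieden, Affine type $A$ geometric crystal on the Grassmannian, J. Combin. Theory Ser. A 167 (2019).
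\bibitem[F2]{F2} G.~Frieden, The geometric $R$-matrix for affine crystals of type $A$, Adv. Math. 391 (2021).
\bibitem[IMN]{IMN} M.~Igarashi, K.~C.~Misra and T.~Nakashima, Ultra-discretization of the $D_4^{(3)}$-geometric crystal to the $G_2^{(1)}$-perfect crystals, Pacific J. Math. 255 (2012).
\bibitem[KK]{KK} S.-J.~Kang and M.~Kashiwara, Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras, Invent. Math. 190 (2012).
\bibitem[KKM]{KKM} S.-J.~Kang, M.~Kashiwara and K.~C.~Misra, Crystal bases of Verma modules for quantum affine Lie algebras, Compositio Math. 92 (1994).
\bibitem[KMN]{KMN} S.-J.~Kang, M.~Kashiwara, K.~C.~Misra, T.~Miwa, T.~Nakashima and A.~Nakayashiki, Affine crystals and vertex models, Int. J. Mod. Phys. A 7, Suppl. 1A (1992).
\bibitem[K1]{K1} M.~Kashiwara, The crystal base and Littelmann's refined Demazure character formula, Duke Math. J. 71 (1993).
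\bibitem[K2]{K2} M.~Kashiwara, Crystal bases of modified quantized enveloping algebra, Duke Math. J. 73 (1994).
\bibitem[K3]{K3} M.~Kashiwara, On level-zero representations of quantized affine algebras, Duke Math. J. 112 (2002).
\bibitem[KNO1]{KNO1} M.~Kashiwara, T.~Nakashima and M.~Okado, Affine geometric crystals and limit of perfect crystals, Trans. Amer. Math. Soc. 360 (2008).
\bibitem[KNO2]{KNO2} M.~Kashiwara, T.~Nakashima and M.~Okado, Tropical $R$ maps and affine geometric crystals, Represent. Theory 14 (2010).
\bibitem[KS]{KS} M.~Kashiwara and Y.~Saito, Geometric construction of crystal bases, Duke Math. J. 89 (1997).
\bibitem[LP1]{LP1} T.~Lam and P.~Pylyavskyy, Affine geometric crystals in unipotent loop groups, Represent. Theory 15 (2011).
\bibitem[LP2]{LP2} T.~Lam and P.~Pylyavskyy, Total positivity in loop groups I: whirls and curls, Adv. Math. 230 (2012).
\bibitem[L]{L} G.~Lusztig, Total positivity in reductive groups, Progr. Math. 123 (1994).
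\bibitem[MN]{MN} K.~C.~Misra and T.~Nakashima, Affine geometric crystal of $A_n^{(1)}$ and limit of Kirillov--Reshetikhin perfect crystals, J. Algebra 507 (2018).
\bibitem[MP]{MP} K.~C.~Misra and S.~Pongprasert, Ultra-discretization of $D_6^{(1)}$-geometric crystal at the spin node, Contemp. Math. 768 (2021).
\bibitem[N1]{N1} T.~Nakashima, Crystallized structure for level 0 part of modified quantum affine algebra, arXiv preprint (1995).
\bibitem[N2]{N2} T.~Nakashima, Geometric crystals on Schubert varieties, J. Geom. Phys. 53 (2005).
\bibitem[N3]{N3} T.~Nakashima, Ultra-discretization of the $G_2^{(1)}$-geometric crystals to the $D_4^{(3)}$-perfect crystals, Progr. Math. 284 (2010).
\bibitem[Z]{Z} X.~Zhu, On the coherence conjecture of Pappas and Rapoport, Ann. of Math. 180 (2014).
\end{thebibliography}
\end{document}
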